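# Counting multi-way contingency tables in quasi-polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $d\ge 3$. We give a randomized algorithm that counts, within relative error $\epsilon$, the $d$-dimensional arrays of non-negative integers with prescribed sums over all coordinate hyperplanes. It also samples such arrays almost uniformly. No assumption is made on the shape of the array or on the sums. For $M$ cells and total sum $N$, the running time is $\exp\{(\ln M)^{O(1)}\}$ times a polynomial in $\epsilon^{-1}$ and $\ln N$. A single log-concave integral, computable in polynomial time, already gives the count within a factor of $\exp\{(\ln M)^{O(1)}\}$. The main new ingredient is an approximate van der Waerden inequality for $d$-dimensional arrays.

## 1. Introduction and main results

**(1.1) Multi-way tables.** Fix $d\ge2$. All implied constants depend only on $d$. A *cell* is an element of $[n_1]\times\cdots\times[n_d]$. A *slice* in direction $t$ is obtained by fixing the $t$-th coordinate, and a *line* in direction $t$ by fixing all the others. For an array $y$, we write $y(\sigma)$ for its sum over a slice $\sigma$ and $|y|$ for its total sum.

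*Margins* are positive integers $\alpha=(\alpha_\sigma)$, one for each slice, which add up to the same number $N$ in every direction. Let $\Sigma(\alpha)$ be the set of non-negative integer arrays $X$ with $X(\sigma)=\alpha_\sigma$ for all $\sigma$. These are the *$d$-way contingency tables* that arise in testing the mutual independence of $d$ categorical variables. They are also the integer points of axial transportation polytopes.

Throughout, $M$ is an integer with $M\ge n_1\cdots n_d$, taken larger than a suitable constant.

**(1.2) Theorem.** *For every fixed $d$ and all margins $\alpha$, the following hold.*

1. *A randomized algorithm computes $|\Sigma(\alpha)|$ within relative error $\epsilon$, with probability at least $2/3$. It also samples a table from a distribution within total variation distance $\epsilon$ of uniform. Its running time is $\exp\{(\ln M)^{O(1)}\}$ times a polynomial in $\epsilon^{-1}$ and $\ln N$.*
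2. *A randomized algorithm, polynomial in $M$ and $\ln N$, computes $|\Sigma(\alpha)|$ within a factor of $\exp\{(\ln M)^{O(1)}\}$, with probability at least $2/3$.*

We count arithmetic operations. The theorem covers all margins, written in binary. It stops short of a polynomial time approximation scheme, whose existence we leave open.

**(1.3) Earlier work.** Counting two-way tables is a classical problem, see [DE85] and [DG95]. Polynomial time approximation schemes were found for large margins [D+97] and for a fixed number of rows [CD03]. Barvinok, Samorodnitsky and Yong [B+07] gave a quasi-polynomial scheme for magic squares, and with Luria [B+10] they extended it to "smooth" margins. The case $d=2$ has recently been settled in polynomial time [Op26], see also [CL26]. So Theorem 1.2 is of interest for $d\ge3$.

These recent algorithms also allow prescribed zero entries. For $d=3$, prescribed zeros encode three-dimensional matching, so no extension in that generality can be expected.

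For $d\ge3$, tables with a fixed number of cells can be counted exactly [Ba94], and the volume method of [D+97] applies when all margins are large. Barvinok and Hartigan [BH10] and Benson-Putnins [Be14] obtained asymptotic formulas when the side lengths are comparable and the typical entries are of comparable size. For arbitrary margins, we know of no earlier approximation scheme that is subexponential in $n_1+\cdots+n_d$, even for $d=3$ and margins in unary.

Our analysis needs bounds for $d$-dimensional permanents. The closest result is due to Barvinok and Samorodnitsky [BS11]. They estimate, within a polynomial factor, the permanent of an array whose entries are within a constant factor of each other. We allow polynomially large ratios, at the price of a quasi-polynomial error.

**(1.4) Idea of the algorithm.** We start from the idea of [B+07], which builds on [Ba08]. The number of tables is the integral of a permanent. Scaling splits the integrand into a log-concave factor $\phi$ and a factor $p$, which is the normalized permanent of a stochastic array. If the scaled array is well spread, the van der Waerden and Bregman–Minc bounds show that $p$ varies little.

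For $d\ge3$, a stochastic array can have permanent zero, so the van der Waerden bound is missing. We prove a substitute. It partitions each direction into a few expanding classes, fixes the number of points in each product of classes, and then applies the matrix inequality one direction at a time.

We also need the scaled array to be well spread for *all* margins. This follows from a Ramsey-type property, proved by switching: among any polylogarithmically many cells, some two can exchange a coordinate at small cost.

Cells lying only in slices with large margins are treated as continuous variables. Finally, the tree walk of Sinclair and Jerrum [SJ89] turns the crude estimate into an accurate one, so $p$ is never computed.

**(1.5) Plan of the paper.** Section 2 sets up the integral. Section 3 states the bounds and deduces Theorem 1.2. Section 4 collects standard facts. Sections 5–7 bound $p$ in terms of the spread, Section 8 bounds the spread, and Section 9 deals with large margins. Section 10 gives two further consequences.

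## 2. The integral representation

**(2.1) High and low slices.** Let $V\ge M^{6d+18}$ and $h=V^{2/3}$. Suppose that some slices are declared *high*, subject to two conditions:

- every high slice has $\alpha_\sigma>V$;
- either every direction has a high slice or none has.

The other slices are *low*. Let $H$ be the set of cells all of whose slices are high, and let $L$ be the set of remaining cells. Let $P_L$ be the polytope of non-negative arrays $y$ on $L$ with $y(\sigma)=\alpha_\sigma$ for all low $\sigma$. Let $\Sigma_L$ be its set of integer points.

If $H=\emptyset$, put $g\equiv G\equiv1$. Otherwise fix $o\in H$, and call a cell of $H$ *free* if it differs from $o$ in at least two coordinates. Given real arrays $\xi$ on $L$ and $x$ on the free cells, we complete them to an array $z=z(\xi,x)$ as follows. A cell of $H$ that differs from $o$ only in coordinate $t$ gets the value that makes its slice in direction $t$ correct. Then $z_o$ is chosen so that $|z|=N$.

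The map $z$ is affine and preserves integrality. If $\xi\in P_L$, then $z$ has all the margins $\alpha$. Changing one coordinate of $(\xi,x)$ by $r$ changes $z$ on $H$ by at most $3d|r|$ in the $\ell^1$ norm. Put
$$g(\xi,x)=\exp\Bigl\{-\frac1h\sum_{c\in H}\max(-z_c,0)\Bigr\},\qquad G(\xi)=\int g(\xi,x)\,dx .$$
The integral converges, because the sum of $z$ over $H$ does not depend on $x$. The function $g$ is log-concave, and hence so is $G$, by Prékopa's theorem on marginals [Pr73]. Moreover, $G(\xi)$ depends only on the slice sums of $\xi$, and
$$|\ln G(\xi)-\ln G(\xi')|\le \frac{3d}{h}\|\xi-\xi'\|_1. \tag{2.1.1}$$

**(2.2) Theorem.** *Let $\delta=M^{d+2}V^{-1/6}$. Then*
$$\sum_{X\in\Sigma_L}G(X)=\bigl(1+O(\delta)\bigr)\,|\Sigma(\alpha)|.$$
*If $L=\emptyset$ and $x$ has density proportional to $g$, then $z(\lfloor x\rfloor)$ is within total variation distance $O(\delta)$ of a uniform table.*

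The proof is in Section 9. Unless stated otherwise, we take $V=M^{6d+18}$ and use the following rule. If $N\le MV$, all slices are low. If $N>MV$, the high slices are those with $\alpha_\sigma>V$, and then every direction has one. In both cases, low margins are at most $MV$.

**(2.3) The density and its factors.** Let $\mathcal S$ be any set of slices with positive integer targets $\alpha_\sigma$. For a non-negative array $y$, let $q_{\mathcal S}(y)$ be the probability that independent Poisson variables with means $y_c$ have sum $\alpha_\sigma$ on every $\sigma\in\mathcal S$. Put
$$\pi(a)=\frac{a^ae^{-a}}{a!},\qquad p_{\mathcal S}(y)=q_{\mathcal S}(y)\Big/\prod_{\sigma\in\mathcal S}\pi(\alpha_\sigma).$$
We drop the subscript when $\mathcal S$ is the set of low slices, and then denote the last product by $\kappa(\alpha)$. Our density is
$$q(\xi)=\sum_{X\in\Sigma_L}\ \prod_{c\in L}\frac{e^{-\xi_c}\xi_c^{X_c}}{X_c!},\qquad \xi\in(0,\infty)^L.$$
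Each summand is the joint density of independent Gamma variables with shapes $X_c+1$. Hence $\int q\,d\xi=|\Sigma_L|$.

The function $K(y,\xi)=y\ln(y/\xi)-y+\xi$ is jointly convex. Therefore
$$\phi(\xi)=\exp\Bigl\{-\min_{y\in P_L}\sum_{c\in L}K(y_c,\xi_c)\Bigr\}$$
is log-concave. Since $P_L$ contains a positive array, the minimizer $y=y(\xi)$ is positive. By Lagrange multipliers,
$$y_c=\xi_c\prod_{\text{low }\sigma\ni c}\lambda_\sigma\quad\text{for some }\lambda_\sigma>0. \tag{2.3.1}$$
We call $y(\xi)$ the *scaling* of $\xi$. Both $q(\xi)/q(y)$ and $\phi(\xi)$ equal $e^{|y|-|\xi|}\prod\lambda_\sigma^{-\alpha_\sigma}$. Thus
$$q(\xi)=\kappa(\alpha)\,p\bigl(y(\xi)\bigr)\,\phi(\xi). \tag{2.3.2}$$

## 3. The bounds and the algorithm

Once a direction is fixed, we write a cell as a pair $(\ell,i)$, where $\ell$ is its line and $i$ is its slice. The *spread* of $y$ is
$$b_{\mathcal S}(y)=\max_{\text{directions}}\ \sum_{\ell}\ \max_{i\in\mathcal S}\frac{y_{\ell i}}{\alpha_i},$$
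where an empty maximum is $0$.

**(3.1) Theorem.** *Let $Q\ge8$, and suppose that in each direction the targets of the slices in $\mathcal S$ add up to at most $Q$. Then, for every non-negative array $y$,*
$$\ln p_{\mathcal S}(y)\le O\bigl(b_{\mathcal S}(y)\ln Q\bigr).$$

**(3.2) Theorem.** *Suppose in addition that $\mathcal S$ consists of all slices, that $y(\sigma)=\alpha_\sigma$ for all $\sigma$, and that $y_c\ge1/Q$ for all $c$. Then*
$$\ln p_{\mathcal S}(y)\ge-\bigl(b_{\mathcal S}(y)\ln Q\bigr)^{O(1)}.$$

When all targets are $1$, the number $p_{\mathcal S}(y)$ is $e^{(d-1)N}$ times the $d$-dimensional permanent of $y$. So Theorem 3.2 is our substitute for the van der Waerden bound.

We use two distributions of $\xi$.

- Under $\mu$, we choose $X\in\Sigma_L$ with probability proportional to $G(X)$. Given $X$, the $\xi_c$ are independent Gamma variables with shapes $X_c+1$.
- Under $\nu$, the density of $\xi$ is proportional to $\phi G$.

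**(3.3) Theorem.** *For a sufficiently large constant $C$, the set*
$$\Omega=\bigl\{\xi\in[M^{-2},2MV]^L:\ b(y(\xi))\le C\ln^8M\bigr\}$$
*satisfies $\mu(\Omega)\ge3/4$ and $\nu(\Omega)\ge3/4$.*

**(3.4) Corollary.** *The number*
$$\kappa(\alpha)\int_{[M^{-2},\,2MV]^L}\phi(\xi)\,G(\xi)\,d\xi \tag{3.4.1}$$
*approximates $|\Sigma(\alpha)|$ within a factor of $\exp\{(\ln M)^{O(1)}\}$.*

**(3.5) The crude estimate.** We use the algorithms of Lovász and Vempala [LV06], [LV07] in the following form. Consider a log-concave function on a box in $\mathbb R^k$ with side lengths in $[1,R]$, whose logarithm is $R$-Lipschitz. Given an evaluation oracle, the function can be integrated within relative error $\epsilon$, and sampled within distance $\epsilon$, in time polynomial in $k$, $\ln R$ and $\epsilon^{-1}$.

We apply this to $\phi(\xi)g(\xi,x)$. The value of $\phi$ is found by convex programming. On the box in (3.4.1), the function $\ln\phi$ is $M^{O(1)}$-Lipschitz. Since
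$$-h\ln g(\xi,x)\ge\|x\|_\infty-N-|\xi|,$$
we may restrict $x$ to a box of side $(MNV)^{O(1)}$ with negligible loss. Hence (3.4.1) is computed within a factor of $2$ in time polynomial in $M$ and $\ln N$. This proves Part 2 of Theorem 1.2.

**(3.6) The accurate estimate.** We now allow zero margins, deleting the corresponding slices. Any non-negative integer margins with equal totals admit a table, as greedy filling shows. Let $\alpha-rc$ be obtained by subtracting $r$ from the margins of the $d$ slices through the cell $c$. For every slice $\sigma$,
$$\alpha_\sigma\,|\Sigma(\alpha)|=\sum_{c\in\sigma}\sum_{r\ge1}|\Sigma(\alpha-rc)|. \tag{3.6.1}$$
Indeed, both sides count the triples $(X,c,r)$ with $X\in\Sigma(\alpha)$, $c\in\sigma$ and $1\le r\le X_c$. A similar recurrence is used in [NW78] to sample partitions.

Put $V'=(M/\epsilon)^{6d+18}$. We build a rooted tree whose nodes $v$ carry margins $\alpha(v)$ and weights $\omega(v)$. The root carries $\alpha$ and $1$. If some slice has $0<\alpha_\sigma(v)\le V'$, take the first such slice. Then $v$ has one child for each $c\in\sigma$ and $r\ge1$ with $\alpha(v)-rc\ge0$. That child carries the margins $\alpha(v)-rc$ and the weight $\omega(v)/\alpha_\sigma(v)$. If there is no such slice, $v$ is a leaf.

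The depth is at most $D=dMV'$, and a node has at most $MV'$ children. By (3.6.1), the number $T(v)=\omega(v)|\Sigma(\alpha(v))|$ is the sum of the corresponding numbers for the children of $v$.

By Section 3.5, we can compute estimates $\widetilde T(v)$ within a factor $\Gamma=\exp\{(\ln M)^{O(1)}\}$ of $T(v)$. At a leaf, all non-zero margins exceed $V'$. There we apply Theorem 2.2 with threshold $V'$ and all slices high. This gives $\widetilde T(v)=(1+O(\epsilon))T(v)$, as well as an almost uniform sample from $\Sigma(\alpha(v))$. In particular, we may assume that the root is not a leaf.

Estimates are computed when first needed and then stored. There are at most $(N+1)^{dM}$ margin vectors, so taking medians of polynomially many trials makes all estimates valid simultaneously, with probability $1-O(\epsilon)$.

Following [SJ89], we run the lazy random walk on the tree in which the edge above $v$ has weight $\widetilde T(v)$. The weighted degrees in the subtree of $v$ add up to at most $2\Gamma D\,T(v)$, while the edge above $v$ has weight at least $T(v)/\Gamma$. So the conductance is at least $1/(4\Gamma^2D)$. The root and the set of leaves each have stationary probability at least $1/(2\Gamma^2D)$. By Section 4.2, the walk started at the root mixes in time polynomial in $\Gamma D$.

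The stationary probability of the leaves, divided by that of the root, equals $\sum_{\text{leaves}}\widetilde T(v)$ divided by the known degree of the root. Estimating the two probabilities by sampling gives $|\Sigma(\alpha)|$ within relative error $O(\epsilon)$.

To sample a table, use the walk to draw a leaf $v$ with probability nearly proportional to $\widetilde T(v)$. Sample a table from $\Sigma(\alpha(v))$, and add $r$ to cell $c$ for each pair $(c,r)$ on the path to $v$. For every $X\in\Sigma(\alpha)$, the weights $\omega(v)$ of the leaves that can produce $X$ add up to $1$. This follows by induction from the counting that gave (3.6.1). So the output is within $O(\epsilon)$ of uniform. Rescaling $\epsilon$ proves Part 1 of Theorem 1.2.

## 4. Preliminaries

**(4.1) Permanents of matrices.** A doubly stochastic $k\times k$ matrix has permanent at least $k!/k^k\ge e^{-k}$ [Eg81], [Fa81].

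If a non-negative $k\times k$ matrix $W$ has row sums $1$ and row maxima $s_a$, then Soules' form of the Bregman–Minc bound [So03] states that $\operatorname{per}W\le\prod_a s_a\Gamma(1+1/s_a)^{s_a}$. Since $\Gamma(1+r)\le e\sqrt r\,(r/e)^r$ for $r\ge1$, we get
$$\operatorname{per}W\le e^{-k}\prod_a e^{\psi(s_a)},\qquad \psi(s)=s\bigl(1-\tfrac12\ln s\bigr). \tag{4.1.1}$$
For $Q\ge8$ and $1/Q\le s\le1$, we have $0\le\psi(s)\le\min(1,s\ln Q)$.

**(4.2) Cheeger's inequality.** A reversible Markov chain with conductance $\Phi$ has second largest eigenvalue at most $1-\Phi^2/2$ [SJ89].

**(4.3) Tilting.** We view a Poisson array with means $y$ as a random multiset of points. For a function $F$ on cells and an event $A$,
$$\mathbf E_y\Bigl[\mathbf 1_A\prod_{\text{points }c}e^{F(c)}\Bigr]=\exp\bigl\{|ye^F|-|y|\bigr\}\ \mathbf P_{ye^F}(A). \tag{4.3.1}$$

**(4.4) Log-concave densities.** If a real random variable $\xi$ has a log-concave density $f$, then
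$$\mathbf P\{f(\xi)<e^{-k}\sup f\}\le e^{-k}, \tag{4.4.1}$$
see [LV07]. The Gamma density with shape $X+1$ is $\pi(X)e^{-K(X,\xi)}$, so in that case
$$\mathbf P\{K(X,\xi)>k\}\le e^{-k}. \tag{4.4.2}$$

**(4.5) The function $K$.** From $\ln x\ge1-1/x$ we obtain
$$K(y,\xi)\ge(\sqrt y-\sqrt\xi)^2,\qquad 0\le\frac{d}{dr}K(y-r,\xi-r)\le\frac{(y-\xi)^2}{(y-r)(\xi-r)}, \tag{4.5.1}$$
the latter for $r<\min(y,\xi)$. The first inequality gives $|\xi-y|\le(1+\sqrt y)(K(y,\xi)+1)$. So, by (2.1.1), changing one coordinate from $y\in[0,MV]$ to $\xi$ changes $\ln G$ by at most
$$M^{-2}\bigl(K(y,\xi)+1\bigr). \tag{4.5.2}$$

## 5. Proof of Theorem 3.1

**(5.1) Splitting.** Replace a slice $\sigma\in\mathcal S$ by $\alpha_\sigma$ copies, each with target $1$ and with entries divided by $\alpha_\sigma$. This multiplies $q_{\mathcal S}$ by
$$\alpha_\sigma!/\alpha_\sigma^{\alpha_\sigma}=\pi(1)^{\alpha_\sigma}/\pi(\alpha_\sigma).$$
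So it changes neither $p_{\mathcal S}$ nor $b_{\mathcal S}$, and we may assume that all targets are $1$.

**(5.2) Removing one direction.** Write $b=b_{\mathcal S}(y)$. Take a direction containing $k\ge1$ slices of $\mathcal S$, and let $\mathcal S'$ consist of the slices of $\mathcal S$ in the other directions. For a line $\ell$ in the chosen direction, put
$$m_\ell=\sum_{i\in\mathcal S}y_{\ell i},\qquad s_\ell=\max_{i\in\mathcal S}y_{\ell i}/m_\ell,$$
ignoring lines with $m_\ell=0$.

For every point, reveal its line and whether it lies in one of these $k$ slices. This decides all the constraints in $\mathcal S'$. The conditional probability of the remaining $k$ constraints is either zero or the permanent of a $k\times k$ matrix with rows $(y_{\ell i}/m_\ell)_i$. By (4.1.1) and (4.3.1),
$$q_{\mathcal S}(y)\le e^{-k}e^{|y'|-|y|}q_{\mathcal S'}(y'),$$
where $y'_{\ell i}=y_{\ell i}e^{\psi(s_\ell)}$ for $i\in\mathcal S$, and $y'=y$ elsewhere. Now
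$$|y'|-|y|\le2\sum_\ell m_\ell\,\psi(s_\ell)\le2b\ln Q\qquad\text{and}\qquad b_{\mathcal S'}(y')\le eb.$$
Hence $p_{\mathcal S}(y)\le Q^{2b}p_{\mathcal S'}(y')$. After at most $d$ steps we reach $p_\emptyset=1$. ∎

## 6. Partitioning the columns of a matrix

Let $(a_{fi})$ be a positive matrix with column sums $1$. For a set $C$ of columns, put $a_{fC}=\sum_{i\in C}a_{fi}$ and
$$P_C(i,j)=\sum_f\frac{a_{fi}a_{fj}}{a_{fC}}\qquad\text{for }i,j\in C.$$
This matrix is symmetric and stochastic. Put $\gamma=1/(128\log_2^2Q)$. Call $C$ *expanding* if $\langle u,(I-P_C)u\rangle\ge\gamma\|u\|^2$ for all $u\in\mathbb R^C$ with zero sum. Singletons are expanding.

**(6.1) Lemma.** *If there are at most $Q$ columns and $\sum_f\max_i a_{fi}\le b$, then the columns can be partitioned into at most $2b(1+\log_2Q)$ expanding sets.*

*Proof.* We use recursive sparse cuts, as in [K+04]. If $C$ is not expanding, Cheeger's inequality gives $S\subset C$ with $0<|S|\le|C|/2$ and
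$$\sum_f\min(a_{fS},a_{f,C\setminus S})\le2\sum_f\frac{a_{fS}\,a_{f,C\setminus S}}{a_{fC}}\le2\sqrt{2\gamma}\,|S|.$$

Start with any set $U$ of columns, and split it in this way until all pieces are expanding. Let each row $f$ follow, at each split, the side on which it has the larger sum. It ends in a piece $C(f)$. A column lies in the smaller set $S$ at most $\log_2Q$ times, so
$$\sum_f\bigl(a_{fU}-a_{f,C(f)}\bigr)\le2\sqrt{2\gamma}\,|U|\log_2Q=|U|/4. \tag{6.1.1}$$

Call a piece $C$ *full* if the rows ending in $C$ have total sum at least $|C|/2$ on $C$. By (6.1.1), the full pieces cover at least half of $U$. The maxima of the rows ending in a full piece add up to at least $1/2$, so there are at most $2b$ full pieces.

Keep the full pieces and repeat with the remaining columns. This takes at most $1+\log_2Q$ rounds. ∎

## 7. Proof of Theorem 3.2

By Section 5.1, we may assume that the cells form $[N]^d$ with $N\le Q$, that all slice sums and targets are $1$, and that $y_c\ge Q^{-d-1}$. Write $b=b_{\mathcal S}(y)\ge1$. The letter $\Lambda$, with or without decorations, denotes quantities between $1$ and $(b\ln Q)^{O(1)}$.

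**(7.1) Classes and blocks.** For $t=d,d-1,\dots,1$, we partition the values of the $t$-th coordinate into *classes*. Suppose this has been done for the coordinates after $t$. Group the cells according to their first $t-1$ coordinates and the classes of their last $d-t$ coordinates. Let $a_{fi}$ be the sum of $y$ over the cells of group $f$ with $t$-th coordinate $i$. Then the column sums are $1$, and $\sum_f\max_ia_{fi}\le b$. Lemma 6.1 gives the classes in direction $t$.

A *block* is a product of $d$ classes. There are $J=O\bigl((b\ln Q)^d\bigr)$ blocks. Round the block sums $y(B)$ down. Each class $C$ then falls short of $|C|$ by a non-negative integer. These deficits have the same total, at most $J$, in every direction. Add any table on the blocks with the deficits as margins. We obtain integers $n_B\ge0$ whose sum over each class $C$ is $|C|$, and which satisfy
$$\sum_B|n_B-y(B)|\le2J.$$

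Consider the Poisson multiset with means $y$. Let $A_0$ be the event that every block $B$ contains $n_B$ points. Let $A_t$ be the event that $A_{t-1}$ holds and every slice in direction $t$ contains exactly one point. We prove by induction that
$$\mathbf P(A_t)\ge\exp\{-tN-\Lambda_t\}. \tag{7.1.1}$$
The case $t=d$ gives the theorem. For $t=0$, we have
$$\mathbf P(A_0)=\prod_B\pi(n_B)e^{-K(n_B,y(B))}\ge e^{-O(J\ln Q)},$$
because $K(n_B,y(B))=O\bigl(|n_B-y(B)|\ln Q\bigr)$.

**(7.2) Concentration.** Assume (7.1.1) for $t-1$. The *history* of a cell consists of its first $t-1$ coordinates and the classes of all its other coordinates. Let $y(\eta)$ be the sum of $y$ over the cells with history $\eta$.

The event $A_{t-1}$ depends only on the histories of the points. From now on we condition on it. There are then $N$ points, with histories $\eta_1,\dots,\eta_N$. For a function $F$ from histories to a Euclidean space, put
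$$S(F)=\sum_{a=1}^NF(\eta_a)-\sum_\eta y(\eta)F(\eta),$$
$$\|F\|_*=\Bigl(\sum_\eta y(\eta)\|F(\eta)\|^2\Bigr)^{1/2}+\max_\eta\|F(\eta)\|.$$

Let $F$ be real-valued with $\|F\|_*\le1$. Apply (4.3.1), and then apply Theorem 3.1 to $ye^F$ and the slices in the first $t-1$ directions. Since $e^F-1-F\le F^2$, we get
$$\mathbf E\,e^{S(F)}\le\exp\{1+\Lambda_{t-1}+O(b\ln Q)\}.$$
By Jensen's inequality, there is $\Lambda$ such that, for all real-valued $F_1,\dots,F_N$,
$$\mathbf E\max_i|S(F_i)|\le\Lambda\max_i\|F_i\|_*. \tag{7.2.1}$$

For vector-valued $F$, apply this to $\langle Z,F\rangle$ and average over a standard Gaussian vector $Z$. There are at most $Q^d$ histories, so the mean of $\|\langle Z,F\rangle\|_*$ is $O(\sqrt{\ln Q})\|F\|_*$. After enlarging $\Lambda$, we therefore also have
$$\mathbf E\,\|S(F)\|\le\Lambda\|F\|_*. \tag{7.2.2}$$

**(7.3) A random matrix.** Let $w_\eta\in\mathbb R^N$ be the distribution of the $t$-th coordinate of a point with history $\eta$. It is supported on one class, where its entries are at least $Q^{-d-2}$. Let $W$ be the matrix with rows $w_{\eta_1},\dots,w_{\eta_N}$. Then
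$$\mathbf P(A_t\mid A_{t-1})=\mathbf E\operatorname{per}W. \tag{7.3.1}$$

Let $s(\eta)$ be the largest entry of $w_\eta$, so that $\|w_\eta\|^2\le s(\eta)$. Let $D_\eta=\operatorname{diag}(w_\eta)-w_\eta w_\eta^{T}$, so that $\langle u,D_\eta u\rangle$ is the variance of $u$ under $w_\eta$. Call $u\in\mathbb R^N$ *balanced* if it has zero sum on each class of direction $t$. Let $b'$ be $b$ times the number of these classes. Our construction gives
$$\sum_\eta y(\eta)w_\eta=\mathbf 1,\qquad\sum_\eta y(\eta)s(\eta)\le b',\qquad\sum_\eta y(\eta)\langle u,D_\eta u\rangle\ge\gamma\|u\|^2, \tag{7.3.2}$$
the last for all balanced $u$.

The vector of column sums of $W$ is $\mathbf 1+\Delta$, where $\Delta=S(w)$. By (7.2.2), $\mathbf E\|\Delta\|\le2\Lambda\sqrt{b'}$.

Put $\tau=\gamma^2/(1024\Lambda^2b')$, and let $\chi(\eta)$ be the indicator of $s(\eta)\le\tau$. Each function $\chi(\eta)w_\eta(i)$ has $*$-norm at most $\sqrt\tau+\tau$. With the Hilbert–Schmidt norm on matrices, the function $\chi(\eta)w_\eta w_\eta^T$ has $*$-norm at most $\sqrt{\tau b'}+\tau$. Hence (7.2.1) and (7.2.2) give
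$$\mathbf E\,\|S(\chi D)\|_{\rm op}\le4\Lambda\sqrt{\tau b'}=\gamma/8.$$
So, with probability at least $1/2$,
$$\|\Delta\|\le8\Lambda\sqrt{b'}\qquad\text{and}\qquad\|S(\chi D)\|_{\rm op}\le\gamma/2. \tag{7.3.3}$$

The histories with $\chi(\eta)=0$ have total mass at most $b'/\tau$. Therefore (7.3.2) and (7.3.3) imply that, for balanced $u$,
$$\sum_{a=1}^N\langle u,D_{\eta_a}u\rangle\ge\frac\gamma2\|u\|^2-\frac{b'}\tau\|u\|_\infty^2. \tag{7.3.4}$$

**(7.4) Its permanent.** Assume (7.3.3). Since $A_0$ holds, exactly $|C|$ rows of $W$ are supported on each class $C$. So $W$ is, up to permutations, a direct sum of positive square matrices. It thus has a doubly stochastic scaling
$$W_{ai}e^{u_i}\Big/\sum_jW_{aj}e^{u_j},$$
and we may take $u$ balanced. Put $R=(d+2)\ln Q$. Comparing two column sums shows that $|u_i-u_j|\le R$ within a class. Hence $\|u\|_\infty\le R$. By the van der Waerden bound,
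$$\ln\operatorname{per}W\ge-N+\sum_a\ln\sum_jW_{aj}e^{u_j}.$$

A random variable $U$ with mean zero and $|U|\le R$ satisfies
$$\ln\mathbf Ee^U\ge R\ln\mathbf Ee^{U/R}\ge R\ln\Bigl(1+\frac{\mathbf EU^2}{3R^2}\Bigr)\ge\frac{\mathbf EU^2}{4R}.$$
Apply this in each row, and use (7.3.4):
$$\ln\operatorname{per}W\ge-N+\langle\Delta,u\rangle+\frac{\gamma\|u\|^2}{8R}-\frac{Rb'}{4\tau}\ge-N-\frac{2R\|\Delta\|^2}{\gamma}-\frac{Rb'}{4\tau}.$$
The right side is at least $-N-\Lambda'$. By (7.3.1), this proves (7.1.1) for $t$. ∎

## 8. Proofs of Theorem 3.3 and Corollary 3.4

Say that two positions $(\ell,i)$ and $(k,j)$ of a positive matrix $(a_{\ell i})$ are *$\rho$-exchangeable* if
$$\rho\,a_{\ell j}a_{ki}\ge a_{\ell i}a_{kj}.$$
This relation is unchanged by scaling rows and columns. For $\rho\ge1$, it holds whenever the two positions share a row or a column.

**(8.1) Lemma.** *Let $\rho\ge1$. Suppose that the column sums are $1$, and that among any $m$ positions some two are $\rho$-exchangeable. Then $\sum_\ell\max_ia_{\ell i}\le m\rho$.*

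*Proof.* In each row $\ell$, choose the position $(\ell,i(\ell))$ of a largest entry. Let $I$ be a maximal set of rows such that no two of their chosen positions are $\rho$-exchangeable. Then $|I|<m$.

The chosen position of any row $k$ is $\rho$-exchangeable with that of some $\ell\in I$. Since $a_{\ell,i(k)}\le a_{\ell,i(\ell)}$, this gives $a_{k,i(k)}\le\rho\,a_{k,i(\ell)}$. Therefore
$$\sum_ka_{k,i(k)}\le\rho\sum_{\ell\in I}\sum_ka_{k,i(\ell)}\le m\rho. \qquad∎$$

**(8.2) Proof of Theorem 3.3.** Put
$$k_0=4\ln M,\qquad m_0=\lceil k_0\rceil,\qquad r_0=720\,k_0m_0,\qquad\theta_0=k_0r_0.$$
Let $Y$ stand for $X$ under $\mu$, and for $y(\xi)$ under $\nu$. In both cases $Y\in P_L$.

*Single entries.* Let $E$ be the event that $K(Y_c,\xi_c)\le k_0$ for all $c$. By (4.4.2), $\mu(E)\ge1-1/M$.

Under $\nu$, suppose that $K(Y_c,\xi_c)>k_0$, and replace $\xi_c$ by $Y_c$. Using the same $Y$ in the definition of $\phi$, we see that $\ln\phi$ increases by at least $K(Y_c,\xi_c)$. By (4.5.2), $\ln(\phi G)$ increases by more than $k_0/2$. Applying (4.4.1) to the conditional density of $\xi_c$ gives $\nu(E)\ge1-1/M$.

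On $E$, (4.5.1) gives
$$|\sqrt{Y_c}-\sqrt{\xi_c}|\le\sqrt{k_0},\qquad\text{and in particular}\quad\xi_c\le2MV. \tag{8.2.1}$$

Next, under either distribution,
$$\mathbf P\{\xi_c\le x\mid\text{the other entries of }\xi\}\le2x. \tag{8.2.2}$$
For $\mu$, this holds because the Gamma densities are at most $1$. For $\nu$, it holds because $e^{2\xi_c}\phi G$ is non-decreasing in $\xi_c$. So all entries are at least $M^{-2}$, with probability at least $1-2/M$.

*Diagonals.* Fix a direction, distinct lines $\ell_1,\dots,\ell_{m_0}$ and distinct low slices $i_1,\dots,i_{m_0}$. Write $\xi_{jk}$ for the entry in the cell $(\ell_j,i_k)$, and $e_{jk}$ for the corresponding unit array. Define the following events.

- $B_0$: $\min(\xi_{jk},\xi_{kj})\le1/8$ for all $j<k$.
- $B_\theta$, for $\theta\ge\theta_0$: the event $E$ holds, $\theta\le\xi_{jj}\le2\theta$ for all $j$, and $\min(\xi_{jk},\xi_{kj})\le\theta/r_0$ for all $j<k$.

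We claim that, under both distributions, each of these events has probability at most
$$e^{m_0}\,2^{-\binom{m_0}2}. \tag{8.2.3}$$
For $B_0$, choose the small entry in each pair and use (8.2.2).

For $B_\theta$, put $\zeta=\theta/r_0\ge k_0$ and $s=\lceil5\zeta\rceil\le6\zeta$. For a set $I$ of pairs $j<k$, let
$$v_I=s\sum_{(j,k)\in I}(e_{jk}+e_{kj}-e_{jj}-e_{kk}).$$
This array is supported on $L$ and has zero slice sums, so adding it does not change $G$. It lowers each diagonal entry by at most $m_0s\le\theta/(120k_0)$. On $B_\theta$, (8.2.1) gives
$$\theta/4\le Y_{jj}\le4\theta\quad\text{for all }j,\qquad\min(Y_{jk},Y_{kj})\le4\zeta\quad\text{for all }j<k. \tag{8.2.4}$$

Under $\mu$, consider the set of $X\in\Sigma_L$ that satisfy (8.2.4). Its translates by the arrays $v_I$ lie in $\Sigma_L$ and have equal probability. They are disjoint, because $I$ is recovered as the set of pairs whose minimum exceeds $4\zeta$. This proves (8.2.3) for $\mu$.

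Under $\nu$, the translates $B_\theta+v_I$ are disjoint for the same reason. For $\xi\in B_\theta$, we bound $\phi(\xi+v_I)$ from below by using the array $Y+v_I\in P_L$. By (4.5.1), the off-diagonal terms $K$ do not increase. On the diagonal we have $(Y_{jj}-\xi_{jj})^2\le12k_0\theta$, so the derivative in (4.5.1) is at most $120k_0/\theta$. Each diagonal term therefore increases by at most $1$. Hence $\phi(\xi+v_I)\ge e^{-m_0}\phi(\xi)$, which proves (8.2.3) for $\nu$.

*Conclusion.* There are at most $dM^{m_0}$ diagonals. We use the $O(\ln M)$ values $\theta=2^j\theta_0\le2MV$ with $j\ge0$. Since $2\ln2>1$, the sum of the bounds (8.2.3) over all these choices tends to $0$ as $M$ grows. So, with probability at least $3/4$, the event $E$ holds, all entries lie in $[M^{-2},2MV]$, and none of the events $B_0$, $B_\theta$ occurs.

Take such a $\xi$. Fix a direction, and consider the matrix $(\xi_{\ell i})$ with $i$ low. For a suitable $m=O(\ln^2M)$, any $m$ positions in distinct rows and columns include $m_0$ whose entries all lie in $(0,\theta_0]$, or all lie in one of the intervals $[\theta,2\theta]$. The corresponding event does not occur, so two of these positions are $\rho$-exchangeable with $\rho=64\theta_0^2=O(\ln^6M)$.

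By (2.3.1), the same property holds for the matrix $(y_{\ell i}/\alpha_i)$, where $y=y(\xi)$. Its column sums are $1$, and Lemma 8.1 gives $b(y)=O(\ln^8M)$. ∎

**(8.3) Proof of Corollary 3.4.** Let $\xi\in\Omega$ and $y=y(\xi)$. We first show that
$$|\ln p(y)|\le(\ln M)^{O(1)}. \tag{8.3.1}$$
The upper bound is Theorem 3.1. For the lower bound, note that all $\xi_c$ and all low margins lie between $M^{-O(1)}$ and $M^{O(1)}$.

Suppose that all slices are low. Comparing two slice sums in (2.3.1) shows that factors $\lambda_\sigma$ in the same direction differ by a factor of at most $M^{O(1)}$. Hence so do any two entries of $y$. Thus $y_c\ge M^{-O(1)}$, and Theorem 3.2 applies with $Q=M^{O(1)}$.

Otherwise, each low slice contains a cell that lies in no other low slice. This gives $\lambda_\sigma\le M^{O(1)}$ for all low $\sigma$. Then $y(\sigma)\ge1$ gives $\lambda_\sigma\ge M^{-O(1)}$, so again $y_c\ge M^{-O(1)}$.

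Now merge the high slices in each direction into one, adding their entries. The set $H$ becomes a single cell. Give it the value in $[1,2)$ that makes the total sum an integer. The new array has positive integer slice sums, which we take as targets, and its spread is at most $b(y)+1$. Meeting all its targets implies meeting the low ones, and the $d$ additional factors $\pi(\cdot)$ are at least $M^{-O(1)}$. So Theorem 3.2 gives (8.3.1).

Let $T_0=\sum_{X\in\Sigma_L}G(X)$. Then
$$\int_\Omega qG\,d\xi=T_0\ \mathbf E_\mu\Bigl[\mathbf 1_\Omega\,\frac{G(\xi)}{G(X)}\Bigr].$$
By (4.4.2) and (4.5.2), the expectation is at most $\bigl(e^{M^{-2}}/(1-M^{-2})\bigr)^M\le2$. It is at least $1/4$, because $\mu(\Omega\cap E)\ge1/2$ and $G(\xi)\ge G(X)/2$ on $E$. By Theorem 2.2, $\int_\Omega qG$ is therefore within a constant factor of $|\Sigma(\alpha)|$.

By (2.3.2) and (8.3.1), the same integral is within a factor of $\exp\{(\ln M)^{O(1)}\}$ of $\kappa(\alpha)\int_\Omega\phi G$. Since $\nu(\Omega)\ge3/4$, the latter is within a factor of $4/3$ of (3.4.1). ∎

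## 9. Proof of Theorem 2.2

We may assume that $H\ne\emptyset$. Let $\mathcal Z$ be the set of integer arrays with margins $\alpha$ that are non-negative on $L$. These are exactly the arrays $z(X,x)$ with $X\in\Sigma_L$ and $x$ integer. Give each of them the weight $g$. The tables are the non-negative members of $\mathcal Z$, and they have weight $1$.

On a unit cube in $x$, the function $\ln g$ varies by at most $3dM/h=O(\delta)$. So both assertions follow once we show that a member of $\mathcal Z$, chosen with probability proportional to its weight, has a negative entry with probability $O(\delta)$.

Suppose that $z_c<0$, where $c\in H$. For each $t$, the slice through $c$ in direction $t$ has sum greater than $V$. So it contains a cell $c^t\ne c$ with $z_{c^t}\ge V/M$. Fix $c,c^1,\dots,c^d$, which can be done in at most $M^{d+1}$ ways, and consider the arrays satisfying these inequalities.

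Put $\tilde c^1=c$. For $t\ge2$, obtain $\tilde c^t$ from $c^t$ by replacing its $t$-th coordinate with that of $c^1$. The array
$$v=\sum_{t=1}^d(e_{\tilde c^t}-e_{c^t})$$
has zero slice sums, and $v_c\ge1$. For integers $0\le s\le V/(dM)$, the entries that decrease on adding $sv$ remain non-negative. So $z+sv\in\mathcal Z$, and the weight is multiplied by at least $\exp\{\min(s,-z_c)/h\}$.

Let $k=\lceil V^{5/6}\rceil$. Translating by $kv$ shows that the arrays under consideration with $z_c\le-k$ have probability at most $e^{-V^{1/6}}$. For those with $-k<z_c<0$, the translates by $jkv$ with $0\le jk\le V/(dM)$ are disjoint. So they have probability at most $dMk/V=O(MV^{-1/6})$. Summing over the choices of $c,c^1,\dots,c^d$ gives $O(\delta)$. ∎

## 10. Concluding remarks

**(10.1) Approximate log-concavity.** Take $M\ge N^d$, so that all slices are low. The function $\phi$ is jointly log-concave in $(\alpha,\xi)$. By Prékopa's theorem and Corollary 3.4, $\ln\bigl(|\Sigma(\alpha)|/\kappa(\alpha)\bigr)$ is within $(\ln M)^{O(1)}$ of a concave function of $\alpha$. This is a multi-way counterpart of Barvinok's Brunn–Minkowski inequality for contingency tables [Ba07].

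**(10.2) Matchings in regular hypergraphs.** Consider a regular $d$-partite $d$-uniform hypergraph with parts of size $N\ge8$ and $\beta N^d$ edges. It has a matching that misses at most $(\beta^{-1}\ln N)^{O(1)}$ vertices.

To see this, give every cell the weight $N^{-d}$, and add $(1-1/N)/(\beta N^{d-1})$ on the edges. The resulting array has slice sums $1$ and spread at most $\beta^{-1}+1$. Condition the Poisson multiset to be a perfect matching of $[N]^d$, and let $k$ be the number of non-edges in it. The non-edges have total weight at most $1$. So (4.3.1) and Theorems 3.1 and 3.2 give $\ln\mathbf Ee^k\le(\beta^{-1}\ln N)^{O(1)}$.

**(10.3) Polynomial time.** The exponent of $\ln M$ that our proof gives is large and grows with $d$. By Section 3.6, any polynomial time estimate of $|\Sigma(\alpha)|$ within a polynomial factor would yield a fully polynomial randomized approximation scheme. We do not know whether (3.4.1) is such an estimate.
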